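\documentclass{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\del}{\delta}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}
\newenvironment{pf}{\begin{proof}}{\end{proof}}

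\title{Arithmeticity and finiteness for birational ball quotient compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By work of Hirzebruch, infinitely many ball quotients can have birational smooth toroidal compactifications. We prove that this is an arithmetic phenomenon. Among the ball quotients whose smooth toroidal compactification is birational to a given surface, all but finitely many are arithmetic, and they fall into finitely many commensurability classes. The main step is an inequality $e(X) \le 337\, \chi(\OO_X)$, valid for the smooth toroidal compactification $X$ of every nonarithmetic ball quotient. We also show that a single rational curve with at most five punctures forces arithmeticity.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:Intro}
%%%%%%%%%%%%%%%%%%%%

Let $\Gam \subset \PU(2,1)$ be a nonuniform lattice, acting on the unit ball $\B^2 \subset \C^2$. We call $\Gam$ \emph{admissible} if it is torsion free and its parabolic elements are unipotent; neat lattices are examples. For admissible $\Gam$, adding an elliptic curve at each cusp of $Y = \B^2/\Gam$ produces a smooth projective surface $X = Y \cup D$, the \emph{smooth toroidal compactification} of $Y$ \cite{AMRT, Mok}. One would like to know which surfaces arise in this way, and from which lattices.

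A fixed surface $X$ compactifies only finitely many ball quotients, because its Euler number determines their volume. Di Cerbo and Stover \cite{DS1} showed that this finite number can be arbitrarily large. In a fixed \emph{birational class} there is no such volume bound. Indeed, Hirzebruch \cite{Hirzebruch} found infinitely many ball quotients birational to one abelian surface. His lattices are all commensurable with the Picard modular group of $\Q(\sqrt{-3})$ \cite{Holzapfel1}. In this paper we show that any infinite family of birational ball quotients is of a similar nature.

\begin{thm}\label{thm:Finite}
Let $S$ be a smooth projective surface. The admissible lattices whose smooth toroidal compactification is birational to $S$ lie in finitely many commensurability classes. Up to conjugacy, all but finitely many of them are arithmetic, and commensurable with the Picard modular group of an imaginary quadratic field of discriminant $\Delta$ with $|\Delta| < 10^9$.
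\end{thm}

The proof uses only the value of $\chi(\OO_S)$, so the same conclusion holds for all smooth toroidal compactifications with a given holomorphic Euler characteristic. When $\chi(\OO_S) = 0$ there are no exceptions. When $S$ is of general type there are only finitely many lattices altogether (see \S\ref{sec:ProofFinite}).

The difficulty lies with the nonarithmetic lattices. They are not classified, and it is not known whether they form finitely many commensurability classes. We handle them by showing that nonarithmeticity constrains the Chern numbers of $X$. Write $e(X)$ for the topological Euler number.

\begin{thm}\label{thm:Chern}
Let $X$ be the smooth toroidal compactification of $\B^2/\Gam$, where $\Gam$ is admissible and nonarithmetic. Then either
\begin{enumerate}
\item $X$ has nonnegative Kodaira dimension and $e(X) \le 30\, \chi(\OO_X)$, or
\item $X$ is rational and $e(X) \le 337$.
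\end{enumerate}
\end{thm}

Thus the volume of a nonarithmetic ball quotient is bounded by a birational invariant of its smooth toroidal compactification. No such bound holds for arithmetic lattices, since the examples of Hirzebruch and their Gaussian analogues \cite{Holzapfel2} have $\chi(\OO_X) = 0$. The theorem also bears on the questions of whether $X$ can have negative Kodaira dimension \cite[Question 2.11]{DD}, or be birational to a K3 or Enriques surface \cite{DS3}. Every smooth toroidal compactification birational to an abelian, bielliptic or irrational ruled surface is arithmetic. So are all but finitely many of those birational to a K3, Enriques or rational surface.

One may also read Theorem \ref{thm:Chern} as an arithmeticity criterion. It rests on another criterion, which involves only one curve.

\begin{thm}\label{thm:Spheres}
Let $\Gam$ be admissible, with smooth toroidal compactification $X$ and boundary $D$. If there is a nonconstant map $\gam : \PP^1 \to X$ such that $\gam^{-1}(D)$ has at most five points, then $\Gam$ is arithmetic. The same holds if $X$ contains a $(-1)$-curve $E$ with $D \cdot E = 7$.
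\end{thm}

Di Cerbo and Stover proved arithmeticity when $e(X) = 1$ by classifying those surfaces \cite{DS2}. They also showed that a $(-1)$-curve meets $D$ in at least four points, and in exactly four when $X$ is birational to an abelian or bielliptic surface \cite{DS3}.

Our starting point is the period map attached to a Galois conjugate of $\Gam$. It goes back to the modular embeddings of Cohen and Wolfart \cite{CW}. Kappes and M\"oller \cite{KM} used its Chern numbers as commensurability invariants, and it is available for all lattices by work of Baldi--Ullmo \cite{BU} and Bader--Fisher--Miller--Stover \cite{BFMS}. The cubic differential used below is a Schwarzian derivative of this map. It is the two-dimensional case of the Wronskian with which Hu and Zhang \cite{HZ} count totally geodesic subvarieties. What we add is a normal form for the period map at the cusps, and its consequences for rational curves. We do not decide whether the arithmetic lattices in Theorem \ref{thm:Finite} are always finite in number when $\chi(\OO_S) > 0$, and we do not expect our constants to be sharp.

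In \S\ref{sec:Prelim} we fix notation and state the facts we need from Hodge theory. Theorems \ref{thm:Spheres}, \ref{thm:Chern} and \ref{thm:Finite} are then proved in \S\S\ref{sec:ProofSpheres}, \ref{sec:ProofChern} and \ref{sec:ProofFinite}, respectively.

%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:Prelim}
%%%%%%%%%%%%%%%%%%%%

\subsection{Ball quotients and their compactifications}\label{ssec:Ball}

Throughout, $\Gam$ is admissible and $Y$, $X$, $D$ are as above. We refer to \cite{AMRT, Mok} for the following description. View $\B^2$ as the set of negative lines for the hermitian form
\[
\langle x, x' \rangle = x_2 \overline{x'_2} + \tfrac{i}{2}\big(x_1 \overline{x'_3} - x_3 \overline{x'_1}\big)
\]
on $\C^3$. Writing $x = (w, z, 1)$ gives \emph{Siegel coordinates} $(z,w)$, in which the ball is defined by
\[
y := -\langle x, x \rangle = \IM w - |z|^2 > 0.
\]
At each cusp we can choose Siegel coordinates so that its stabilizer $P \subset \Gam$ consists of Heisenberg translations
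\begin{equation}\label{eq:Heis}
(z, w) \mapsto \big(z + \lam,\ w + 2i\overline{\lam} z + i|\lam|^2 + t\big), \qquad \lam \in \C,\ t \in \R,
\end{equation}
and the center of $P$ is generated by $w \mapsto w + 1$. The numbers $\lam$ form a lattice $\Lambda \subset \C$. The commutator of two elements with parameters $\lam, \mu$ translates $w$ by $\pm 4 \IM(\overline{\lam}\mu)$. Local coordinates on $X$ are given by $z$ and $q = e^{2\pi i w}$. The boundary curve is $T = \{q = 0\} \cong \C/\Lambda$, and $-T^2 = 4 \operatorname{area}(\C/\Lambda)$. The bundle $\Omega = \Omega^1_X(\log D)$ has local frame $dz, dw$ along $T$.

Put $e = e(X)$, $\chi = \chi(\OO_X)$ and $\del = -D^2 = K_X \cdot D$. The invariant K\"ahler form
\[
\omega = -\frac{3i}{2\pi} \partial \overline{\partial} \log y
\]
represents $K_X + D$, and $\int_Y \omega^2 = (K_X + D)^2 = 3e > 0$ by proportionality \cite{Mumford}. With Noether's formula this gives
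\begin{equation}\label{eq:Numbers}
K_X^2 = 3e - \del = 12\chi - e, \qquad \del = 4e - 12\chi.
\end{equation}
By Wang's theorem \cite{Wang}, there are finitely many conjugacy classes of $\Gam$ with $e$ bounded.

Let $\gam : \PP^1 \to X$ be nonconstant, and let $n$ be the number of points in $\gam^{-1}(D)$. Then $n \ge 3$, and the Ahlfors--Schwarz lemma gives
\begin{equation}\label{eq:AS}
0 < \deg \gam^*(K_X + D) \le \tfrac{3}{2}(n - 2).
\end{equation}
A smooth rational curve that is totally geodesic in $Y$ meets $D$ transversally and realizes equality. In particular, a $(-1)$-curve $E$ has $D \cdot E \ge 4$, and it can be totally geodesic only if $D \cdot E = 4$. See \cite[\S 2]{DS3}.

\subsection{Galois conjugates and Hodge theory}\label{ssec:Hodge}

Choose a neat normal subgroup of finite index in the preimage of $\Gam$ in $\SU(2,1)$, and identify it with its image $\Gam' \subset \Gam$. Its standard representation underlies a polarized complex variation of Hodge structure (VHS) on $\B^2/\Gam'$, whose Hodge filtration is given by the tautological line. We use the following facts.

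\begin{enumerate}
\item[(H1)] The numbers $\tr \Ad g$, $g \in \Gam$, are algebraic integers \cite[Thm.\ 1.3.1]{BU}, \cite[Thm.\ 1.5]{BFMS}. Hence, if $\Gam$ is nonarithmetic, some automorphism $\sig$ of $\C$ does not fix them all. The $\sig$-conjugate of the standard representation of $\Gam'$ is irreducible and rigid \cite{GR}, and so underlies a VHS \cite[Ch.\ 10]{Mochizuki}. See also \cite[\S 2.2]{HZ}.

\item[(H2)] A VHS on a smooth quasiprojective variety is a direct sum of VHS with irreducible monodromy. On an irreducible local system, the Hodge filtration is unique up to renumbering \cite[Prop.\ 1.13]{Deligne}.

\item[(H3)] Suppose that a VHS has unipotent monodromy $\exp N$ about a smooth divisor $\{q = 0\}$, where $q = e^{2\pi i w}$. Then the flag $\exp(-wN) F^\bullet$ extends holomorphically over $q = 0$. Each limit flag $F_0^\bullet$ belongs to a mixed Hodge structure for which $N$ has type $(-1,-1)$. In particular $N F_0^p = \operatorname{im} N \cap F_0^{p-1}$. See \cite{Schmid}, and \cite{Deng, SS} for complex coefficients.

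\item[(H4)] For a VHS on a punctured compact curve with unipotent local monodromy, extend the Hodge bundles as in (H3). Their degrees sum to zero. A subbundle of the last graded piece $\Gr_F^{p_{\min}}$ has degree at most zero, and if equality holds it comes from a flat direct summand \cite{Simpson}.
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:Spheres}}\label{sec:ProofSpheres}
%%%%%%%%%%%%%%%%%%%%

In this section and the next, $\Gam$ is nonarithmetic and $\sig$ is as in (H1). The first step is to show that the conjugate period map is a self-map of the ball, and that at each cusp it is very close to a translation.

\begin{prop}\label{prop:Cusp}
There are a representation $\rho : \Gam \to \PU(2,1)$, conjugate in $\PGL_3(\C)$ to $g \mapsto \sig(g)$ or to its dual, and a $\rho$-equivariant holomorphic map $f : \B^2 \to \B^2$ with the following property. At each cusp, for suitable Siegel coordinates on the target, $\rho$ is the identity on $P$ and
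\[
f(z, w) = (z, w + c) + \xi(z, q).
\]
Here $\xi$ is holomorphic, vanishes for $q = 0$, and is not identically zero. Moreover, $\IM c > 0$ and $y \circ f \ge y$.
\end{prop}

\begin{pf}
Pull the VHS of (H1) back to $\B^2$. By the uniqueness in (H2), its Hodge flag is equivariant under all of $\Gam$. The monodromy is irreducible and contains nontrivial unipotent elements, so the Hodge numbers are $(1,2)$, $(2,1)$ or $(1,1,1)$, in consecutive degrees.

Fix a cusp and a point of its boundary curve. Let $N$ be the logarithm of the monodromy of $w \mapsto w+1$, which has rank one. By (H3), $N$ induces a nonzero map $\Gr^p_{F_0} \to \Gr^{p-1}_{F_0}$ for some $p$. After dualizing if necessary, we may assume that $F^p$ is a line. The image of $P$ is unipotent and nonabelian, so in some basis it is upper triangular and $N$ is the elementary matrix $E_{13}$. Since $N F_0^p \neq 0$, we can write $F^p = [w' : z' : 1]$, where
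\[
z' = g(z) + O(q), \qquad w' = w + c(z) + O(q)
\]
with $g$ and $c$ meromorphic on $\C$. An element of $P$ changes $g$ by the $(2,3)$ entry of its image. These entries are not all zero, because the image is nonabelian. So $g$ is nonconstant, and $(z,w) \mapsto (z',w')$ has rank two somewhere. Griffiths transversality now forces $F^{p-1} = \C^3$.

Thus the Hodge numbers are $(1,2)$, and the line $F^p$ defines a map $f$ to the ball determined by the polarization. The polarization is unique up to a scalar, so $\Gam$ acts on this ball. This gives $\rho$. Furthermore, (H3) now shows that $N F_0^p \ne 0$ at every point of $D$.

Consider any cusp. Choose Siegel coordinates on the target in which $\rho(P)$ consists of Heisenberg translations and the central generator acts by $w' \mapsto w' \pm 1$. Then
\[
f = \big(g(z),\ \pm w + c(z)\big) + O(q)
\]
with $g$ and $c$ entire, and the sign is $+$ because $\IM w' > 0$. Suppose that $\rho$ sends the element \eqref{eq:Heis} to the one with parameters $(\lam', t')$. Then $g(z + \lam) = g(z) + \lam'$, so $g(z) = \al z + \beta$ and $\lam' = \al\lam$. Comparing commutators gives $|\al| = 1$. After a rotation and a Heisenberg translation of the target, $g(z) = z$. Equivariance now reads $c(z + \lam) - c(z) = t' - t$. So $c$ is affine with real periods, hence constant, and $t' = t$.

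This proves the formula for $f$. If $\xi = 0$, then $f$ is an element of $\PGL_3(\C)$ conjugating $\Gam$ to $\rho(\Gam)$. Then $\sig$ fixes every $\tr \Ad g$, contrary to its choice.

For the last assertion we use Julia's argument, as in boundary versions of the Schwarz lemma \cite{BK}. The quantity
\[
|\langle x, x' \rangle|^2 / y(x) y(x')
\]
is an increasing function of the distance from $x$ to $x'$, so $f$ does not increase it. Take $x'$ to be the point $(0, iR)$ and let $R \to \infty$. The quantity is asymptotic to $R/4y(x)$ before applying $f$ and to $R/4y(f(x))$ afterwards. Hence $y \circ f \ge y$. Write $\xi = (\xi_1, \xi_2)$ and average this inequality over $\RE w \in [0,1]$ to get
\[
\IM c \ge \int_0^1 |\xi_1|^2 \, d\RE w .
\]
If $\IM c = 0$, then $\xi_1 = 0$. In that case $\IM \xi_2$ is nonnegative with mean zero, so $\xi_2 = 0$ as well. This contradiction shows that $\IM c > 0$.
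\end{pf}

The bundle $f^*\Omega^1_{\B^2}$ descends to $Y$. Extend it to a bundle $W$ on $X$ using the frame $dz', dw'$ at each cusp, and set $M = \det W$. The Jacobian $J = \det df$ is a section of $\OO(K_X + D) \otimes M^{-1}$ with no zeros on $D$.

Next, in affine coordinates on the source and target, consider the cubic form
\[
\Psi(u) = df(u) \wedge d^2 f(u, u).
\]
For a projective transformation $h$, the vector $d^2h(u,u)$ is proportional to $dh(u)$. So $\Psi$ does not depend on the affine charts, and it descends to $Y$. At a cusp we have $d^2 f = d^2 \xi = O(q)$. Therefore
\begin{equation}\label{eq:Psi}
\Psi \in H^0\big(X,\ \Sym^3 \Omega \otimes M^{-1} \otimes \OO(-D)\big).
\end{equation}

\begin{lem}\label{lem:Cube}
At a general point of $X$, the binary cubic $\Psi$ is neither zero nor the cube of a linear form.
\end{lem}

\begin{pf}
Count zero as a cube, and suppose that $\Psi$ is a cube everywhere. At a cusp, let $q^\nu(\phi(z), \psi(z))$ be the first nonzero term of $\xi$, and put $\eta = 2\pi i \nu$. For $u = \partial_z + r \partial_w$, the expansion of $\Psi(u)$ begins with $q^\nu$ times
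\begin{equation}\label{eq:Lead}
\psi'' + 2\eta\psi' r + \eta^2 \psi r^2 - r\big(\phi'' + 2\eta\phi' r + \eta^2\phi r^2\big).
\end{equation}
Cubes form a closed cone, so \eqref{eq:Lead} is a cube for every $z$. If $\phi = 0$, it has degree exactly two in $r$, which is impossible. So $\phi \ne 0$, and \eqref{eq:Lead} equals $-\eta^2 \phi\, (r - r_0)^3$ for a meromorphic function $r_0(z)$. The coefficients of $r^2$ and $r$ give
\[
\eta\psi = 2\phi' + 3\eta\phi r_0, \qquad 2\eta\psi' - \phi'' = -3\eta^2\phi r_0^2 .
\]
Eliminating $\psi$, we find that $p = \eta r_0 + \phi'/\phi$ satisfies
\begin{equation}\label{eq:Riccati}
2p' + p^2 = (\phi'/\phi)' .
\end{equation}

Since $f$ commutes with $P$, both $q^\nu \phi$ and $\Psi$ are $P$-invariant. It follows from \eqref{eq:Heis} that, for $\lam \in \Lambda$,
\[
\frac{\phi'}{\phi}(z + \lam) = \frac{\phi'}{\phi}(z) - 2i\eta\overline{\lam}, \qquad r_0(z + \lam) = r_0(z) + 2i\overline{\lam}.
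\]
So $p$ is an elliptic function. It is not constant: otherwise $\phi'/\phi$ would be affine by \eqref{eq:Riccati}, whereas $\lam \mapsto \overline{\lam}$ is not complex linear. The right side of \eqref{eq:Riccati} has at most double poles, so the poles of $p$ are simple. At a pole where $\phi$ has order $k \ge 0$, the residue $\varrho \ne 0$ satisfies $\varrho^2 - 2\varrho = -k$. Thus $\varrho = 2$ if $k = 0$, and $\RE \varrho = 1$ if $k \ge 1$. But the residues of an elliptic function sum to zero, a contradiction.
\end{pf}

We now compare $\Omega$ and $W$ on rational curves. Given a nonconstant map $\gam : \PP^1 \to X$, write
\[
\gam^*\Omega = \OO(d_1) \oplus \OO(d_2), \qquad \gam^*W = \OO(s_1) \oplus \OO(s_2),
\]
with $d_1 \le d_2$ and $s_1 \le s_2$. Put $d = d_1 + d_2$, $s = s_1 + s_2$ and $m = \deg \gam^* D$.

\begin{prop}\label{prop:Curves}
With this notation:
\begin{enumerate}
\item[(a)] $0 < s < d$.
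\item[(b)] $d_2 \le 2d_1$ and $s_2 \le 2s_1$. If either is an equality, then the image of $\gam$ is totally geodesic in $Y$.
\item[(c)] $s$ is divisible by $3$ if and only if $d$ is.
\item[(d)] If $3d_2 < m + s$, then $d - s \ge 3$.
\end{enumerate}
\end{prop}

\begin{pf}
(a) The forms $\omega$ and $f^*\omega$ are the Chern forms of metrics on $K_X + D$ and $M$. In the frames above, these metrics are $y^3$ and $(y \circ f)^3$, which grow like $|\log |q||^3$. So $d$ and $s$ are the integrals of the two forms along $\gam$. The Schwarz lemma gives $f^*\omega \le \omega$, and $f$ is nonconstant along $\gam$ near a puncture. Hence $0 < s \le d$.

If $s = d$, the two forms agree along $\gam$. Then $\log(y \circ f / y)$ is harmonic on a punctured disc about a point of $\gam^{-1}(D)$. It is nonnegative and tends to zero at the puncture, so it vanishes identically. This is impossible, since $y \circ f - y$ tends to $\IM c > 0$.

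(b) Pass to a finite cover of the punctured sphere that lifts to $\B^2/\Gam'$, and divide all degrees by the degree of the cover. Let $\ell$ be the extended Hodge line of the VHS attached to $f$, and let $Q$ be the rank two quotient. In the frame of (H3), $\ell$ is spanned by $(w' - w, z', 1)$. So the identification of $W^\vee$ with $\Hom(\ell, Q)$ holds across the punctures. Since $\deg Q = -\deg \ell$, we get $\deg \ell = s/3$. The summand $\OO(-s_1)$ of $\gam^*W^\vee$ then gives a subbundle of $Q$ of degree $s/3 - s_1$. By (H4) this is at most zero, that is, $s_2 \le 2s_1$. Equality forces the monodromy along the curve to be reducible. The same argument, with the identity map in place of $f$, applies to $d_1$ and $d_2$.

Reducibility is preserved by $\sig$ and by duality. So in either case of equality, the standard VHS is reducible along the curve. By (H2), the tautological line then stays in a proper flat subspace. In other words, a lift of the curve to $\B^2$ lies in a projective line.

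(c) Consider the flat $\PP^2$-bundle on $\gam^{-1}(Y)$ with monodromy $\rho$, extended over the punctures as in (H3). Topologically it is classified by an element of $\pi_1(\PGL_3(\C)) = \Z/3$. The map $f$ defines a section with normal bundle $\gam^*W^\vee$, so this element is trivial if and only if $3 \mid s$.

On the other hand, take standard loops around the punctures with product $1$, and lift their monodromies to unipotent matrices. The product of these matrices is a scalar cube root of unity. They define a lift of our bundle to an $\SL_3(\C)$-bundle away from one further point, and this scalar is the monodromy around that point. Hence the bundle is topologically trivial if and only if the scalar is $1$. That condition is unchanged by $\sig$ and by duality. Applied to the standard representation, it says that $3 \mid d$.

(d) By \eqref{eq:Psi}, $\gam^*\Psi$ is a section of a sum of line bundles of degree at most $3d_2 - m - s < 0$. So it vanishes. The section $\gam^*J$ has $d - s > 0$ zeros, none of them at a puncture. It suffices to show that each has order at least three.

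Let $t$ be a local coordinate at a zero. Lift $\gam$ to the ball, and let $A(t)$ and $B(t)$ be the values of $df$ and $d^2f$ at $\gam(t)$. As $\Psi = 0$ along $\gam$, the vector $A^{-1}B(u,u)$ is proportional to $u$ for every $u$. Hence
\[
B(u, v) = \al(u) A v + \al(v) A u
\]
for a linear form $\al$ depending meromorphically on $t$. In particular,
\begin{equation}\label{eq:ODE}
\dot A v = \al(\dot\gam) A v + \al(v) A \dot\gam, \qquad \dot J / J = 3\al(\dot\gam).
\end{equation}
So $\al$ has a pole at $0$. Since $2\al(u) A u = B(u,u)$ is holomorphic for every $u$, we get $A(0) = 0$. Thus $J$ vanishes to order at least two. If the order is exactly two, then $A = tA_0 + \cdots$ with $A_0$ invertible, and so $\al = \al_0/t + \cdots$ with $\al_0(\dot\gam(0)) = 2/3$. The constant term of the first equation in \eqref{eq:ODE} then gives
\[
v/3 = \al_0(v)\, \dot\gam(0)
\]
for all $v \in \C^2$, which is absurd.
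\end{pf}

\begin{proof}[Proof of Theorem \ref{thm:Spheres}]
We continue to assume that $\Gam$ is nonarithmetic, and show that neither kind of curve exists. Parts (a) and (b) of Proposition \ref{prop:Curves} give $2 \le s < d$ for every $\gam$. Then $d = 3$ is excluded by (c). If $d = 4$, then $m \ge n \ge 5$ by \eqref{eq:AS}, and $d_2 = 2$ by (b). So (d) applies and gives $s \le 1$, a contradiction. Hence $d \ge 5$, and \eqref{eq:AS} yields $n \ge 6$.

Now let $E$ be a $(-1)$-curve with $D \cdot E = m \equiv 1 \pmod 3$. Then $d = m - 1$, so $3 \mid s$ by (c). Since $m \ne 4$, the curve $E$ is not totally geodesic, and (b) excludes $s = 3$. Therefore
\begin{equation}\label{eq:OneModThree}
6 \le M \cdot E < D \cdot E - 1 .
\end{equation}
In particular, $D \cdot E \neq 7$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:Chern}}\label{sec:ProofChern}
%%%%%%%%%%%%%%%%%%%%

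By Theorem \ref{thm:Spheres}, every rational curve $C \subset X$ satisfies $D \cdot C \ge 6$. We first treat rulings that meet $D$ in few points.

\begin{prop}\label{prop:Ruling}
Suppose that $X$ fibers over a curve with general fiber $C \cong \PP^1$, and that $D \cdot C \le 16$. Then $\chi = 1$ and $e = 147$.
\end{prop}

\begin{pf}
Put $m = D \cdot C$. Some component of $D$ dominates the base, so the base has genus at most one and $\chi \in \{0, 1\}$. Each fiber has at most two components counted with multiplicity, since each contributes at least $6$ to $m$. So a singular fiber is a sum $E + E'$ of two $(-1)$-curves. Neither has degree $7$ on $D$. Hence, up to order, $(D \cdot E, D \cdot E')$ is one of
\[
(6,6), \quad (6,8), \quad (6,9), \quad (8,8), \quad (6,10).
\]

Suppose that the type $(6,10)$ occurs. Then $M \cdot E \ge 2$, and $M \cdot E' \ge 6$ by \eqref{eq:OneModThree}. So a general fiber has $m = 16$, $d = 14$ and $s \ge 8$, and $d_2 \le 9$ by Proposition \ref{prop:Curves}(b). On this fiber, the bundle in \eqref{eq:Psi} is a sum of four line bundles. Apart from the one coming from $\Sym^3 \OO(d_2)$, they have degree at most
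\[
d_1 + 2d_2 - m - s \le 14 + 9 - 24 < 0 .
\]
So $\Psi$ is a cube at every point of a general fiber, contrary to Lemma \ref{lem:Cube}.

Let $E_i + E_i'$, $1 \le i \le b$, be the singular fibers, and put $j_i = D \cdot E_i$. Then $e = b + 4\chi$, so \eqref{eq:Numbers} gives $K_X^2 = 8\chi - b$ and $\del = 4b + 4\chi$. The divisor $G = mK_X + 2D$ has $G \cdot C = 0$ and $G \cdot E_i = 2j_i - m$. Hence it is numerically equivalent to $\sum (m - 2j_i) E_i$ plus a multiple of $C$. Computing $G^2$ in two ways gives
\[
m^2 K_X^2 + 4(m - 1)\del = -\sum_i (m - 2j_i)^2,
\]
that is,
\begin{equation}\label{eq:Ruling}
\sum_{i=1}^b \big( j_i(m - j_i) - 4(m - 1) \big) = (2m^2 + 4m - 4)\, \chi .
\end{equation}
If $b = 0$, this gives $\chi = 0$ and then $e = 0$, which is impossible. The four remaining types have different values of $m$, so all singular fibers have the same type. Their contributions to the left side of \eqref{eq:Ruling} are $-8$, $-4$, $-2$ and $4$, respectively. The right side is nonnegative, so the type is $(8,8)$ and $4b = 572\chi$. Thus $\chi = 1$ and $e = 147$.
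\end{pf}

\begin{proof}[Proof of Theorem \ref{thm:Chern}]
Consider any sequence of contractions of $(-1)$-curves
\[
X = X_0 \to X_1 \to \cdots \to X_k .
\]
Let $D_i \subset X_i$ be the image of $D$, let $E_i \subset X_i$ be the curve contracted at the next step, and put $m_i = D_i \cdot E_i$. The total transform of $E_i$ on $X$ is a sum of rational curves, so $m_i \ge 6$. Therefore
\begin{equation}\label{eq:Blowdown}
\del = K_{X_k} \cdot D_k + \sum_{i} m_i \ge K_{X_k} \cdot D_k + 6k .
\end{equation}

Suppose that $X$ has nonnegative Kodaira dimension, and let $X_k$ be its minimal model. Then $K_{X_k}$ is nef, so $\del \ge 6k$. Also $k = e - e(X_k) \ge e - 12\chi$ by Noether's formula. Thus $4e - 12\chi \ge 6e - 72\chi$, which is $e \le 30\chi$.

Now suppose that $X$ has negative Kodaira dimension. As in the proof of Proposition \ref{prop:Ruling}, $X$ is either rational, with $\chi = 1$, or ruled over an elliptic curve, with $\chi = 0$. Set $\tau = 2/17$ and run the minimal model program for the klt pair $(X, \tau D)$ \cite{KollarMori}. A component $T$ of $D_i$ with $T^2 < 0$ satisfies
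\[
(K_{X_i} + \tau D_i) \cdot T \ge (K_{X_i} + T) \cdot T \ge 0,
\]
so it is never contracted. Every contracted curve therefore has negative canonical degree and is a $(-1)$-curve. So the program is a sequence as above, with $\tau m_i < 1$. There are three possible outcomes.

Suppose first that $K_{X_k} + \tau D_k$ is nef. Each contraction increases the self-intersection of $K + \tau D$ by $(1 - \tau m_i)^2 \le (5/17)^2$. Moreover $k \le e$, because $e(X_k) \ge 0$. Since $(K_X + \tau D)^2 = 3e - (1 - \tau)^2 \del$, we obtain
\[
0 \le 17^2 (K_{X_k} + \tau D_k)^2 \le 867 e - 225(4e - 12\chi) + 25 e = 2700\chi - 8e .
\]
Hence $\chi = 1$ and $e \le 337$.

Suppose next that $X_k = \PP^2$ and $\tau \deg D_k < 3$. Then $\chi = 1$, $k = e - 3$ and $\deg D_k \le 25$. So \eqref{eq:Blowdown} gives $4e - 12 \ge -75 + 6(e - 3)$, and $e \le 40$.

Finally, suppose that $X_k$ is a $\PP^1$-bundle on whose fibers $K_{X_k} + \tau D_k$ is negative. Then $D$ has degree at most $16$ on a fiber, and Proposition \ref{prop:Ruling} applies. In every case $X$ is rational and $e \le 337$.
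\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:Finite}}\label{sec:ProofFinite}
%%%%%%%%%%%%%%%%%%%%

It remains to consider arithmetic lattices. Up to conjugacy, a nonuniform arithmetic lattice in $\PU(2,1)$ is commensurable with the Picard modular group $\PU(2,1;\OO_F)$ of an imaginary quadratic field $F$. We bound the discriminant by comparing the volume of $Y$ with that of its horoballs, in the spirit of \cite{Parker, BT}. The horoballs will be too large to embed, but their overlaps are sparse.

\begin{prop}\label{prop:Disc}
Suppose that $\Gam$ is admissible and commensurable with $\PU(2,1;\OO_F)$, where $F$ has discriminant $\Delta$. If $|\Delta| \ge 10^9$, then $K_X^2 > 0$.
\end{prop}

\begin{pf}
At each parabolic fixed point, the translation $w \mapsto w + 1$ has a unipotent lift $1 + N_v$, where
\[
N_v(x) = i\langle x, v \rangle v
\]
for a null vector $v$, unique up to a scalar of modulus one. In Siegel coordinates at that point, $v = (\sqrt 2, 0, 0)$. A power of $1 + N_v$ lies in $\SU(2,1;\OO_F)$, so $N_v$ is defined over $F$ in the basis defining that group. A product of such lifts is then defined over $F$ and has a power in $\SU(2,1;\OO_F)$. So its trace lies in $\OO_F$. Expanding, we see that
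\[
\tr(N_v N_{v'}) \in \OO_F, \qquad \tr(N_v N_{v'} N_{v''}) \in \OO_F .
\]

Attach to each $v$ the horoball
\[
H_v = \{ h_v < 3 \}, \qquad h_v(x) = -|\langle x, v \rangle|^2 / \langle x, x \rangle .
\]
Fix $v$ and use its Siegel coordinates, so that $H_v = \{y > 1/6\}$. Any other parabolic fixed point has vector $v' = \mu(t + i|\zeta'|^2, \zeta', 1)$ with $t \in \R$. The number
\[
a' = |\mu|^2/2 = -\tr(N_v N_{v'})
\]
is a positive integer. For $x = (w,z,1)$, the real part of $\langle x, v'/\mu \rangle$ is $-(y + |z - \zeta'|^2)/2$. Hence
\[
h_{v'}(x) \ge \frac{a'\,(y + |z - \zeta'|^2)^2}{2y} \ge \max\Big\{ \frac{a' y}{2},\ 2|z - \zeta'|^2 \Big\}.
\]
So if $x \in H_v \cap H_{v'}$, then $a' < 36$ and $|z - \zeta'|^2 < 3/2$.

Suppose that $H_{v'}$ and $H_{v''}$ both meet $H_v$, and that $\zeta' \ne \zeta''$. We have $\tr(N_v N_{v'} N_{v''}) = -i\langle v, v''\rangle \langle v'', v' \rangle \langle v', v \rangle$, and so
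\[
\IM \tr(N_v N_{v'} N_{v''}) = a' a'' |\zeta' - \zeta''|^2 .
\]
A nonzero imaginary part of an element of $\OO_F$ has absolute value at least $\sqrt{|\Delta|}/2$. Hence $|\zeta' - \zeta''|^2 \ge \sqrt{|\Delta|}/2592$. Thus the discs of squared radius $\sqrt{|\Delta|}/10368$ about the distinct points $\zeta'$ are disjoint. The concentric discs of squared radius $3/2$ therefore cover a fraction at most
\[
15552/\sqrt{|\Delta|} < 1/2
\]
of the boundary curve $T = \C/\Lambda$.

Let $U_v$ be the set of points of $H_v$ lying in no other horoball. We have shown that $U_v/P$ has more than half the volume of $H_v/P$. The form $\omega^2$ is $9/(2\pi^2 y^3)$ times Lebesgue measure, and $\C/\Lambda$ has area $-T^2/4$. So
\[
\int_{U_v/P} \omega^2 > \frac12 \int_{H_v/P} \omega^2 = \frac{81}{8\pi^2}\,(-T^2) > -T^2 .
\]
The sets $U_v/P$, one for each cusp, embed disjointly in $Y$. Summing over the cusps gives $3e > \del$, and $K_X^2 > 0$ by \eqref{eq:Numbers}.
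\end{pf}

\begin{proof}[Proof of Theorem \ref{thm:Finite}]
If $X$ is birational to $S$, then $\chi = \chi(\OO_S)$. By Wang's theorem, only finitely many conjugacy classes of $\Gam$ satisfy $e \le 337\chi$, and none do if $\chi \le 0$. Every other $\Gam$ is arithmetic by Theorem \ref{thm:Chern}. It also has $K_X^2 = 12\chi - e < 0$, so $|\Delta| < 10^9$ by Proposition \ref{prop:Disc}. There are finitely many such fields, and each gives one commensurability class.
\end{proof}

We close by justifying the remark on surfaces of general type made in \S\ref{sec:Intro}. Let $S$ be minimal of general type, and let $X \to S$ consist of $k$ contractions, with $D_S$ the image of $D$. For any admissible $\Gam$, the multiplicities $m_i$ in \eqref{eq:Blowdown} are at least $4$. Put $c_S = 4e(S) - 12\chi$, so that $\del = 4k + c_S$. Then
\[
K_S \cdot D_S = \del - \sum m_i \le c_S, \qquad D_S^2 = \sum m_i^2 - \del \ge 12k - c_S .
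\]
The Hodge index theorem bounds $D_S^2$, and hence $k$, in terms of $S$. By Wang's theorem there are finitely many such $\Gam$ up to conjugacy.

\end{document}
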